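\documentclass[journal,onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,cite,algorithm,algorithmic}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{pf}{\par{\it Proof:}\ }{\hfill$\square$\par\medskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathsf{D}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Faster Encoding and Decoding of Reed--Solomon Codes\\ at Every Rate Based on a Fast Cauchy Transform}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an $(n,k)$ Reed--Solomon (RS) code over $\F_{2^m}$ with redundancy $r=n-k$, methods based on the fast Fourier transform (FFT) encode in $O(n\log r)$ field operations and decode in $O(n\log r+r\log^2r)$. We remove almost a full logarithmic factor from both terms. There is an absolute constant $\gamma<1$ such that every generalized RS code over $\F_{2^m}$ of length $n>2^{m-1}$ can be systematically encoded in $O(n(\log\log r)^\gamma)$ field operations, and any $e\le r/2$ errors can be corrected in $O((n+e\log e)(\log\log r)^\gamma)$ field operations. The bounds hold for every rate and every $m$. They rest on a new method for multiplying a vector by the Cauchy matrix of an additive subspace.
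\end{abstract}

\section{Introduction}

Reed--Solomon (RS) codes~\cite{RS} are used throughout communication and storage, and the cost of decoding them has been studied for six decades. Let $n$ be the length, $k$ the dimension, and $r=n-k$ the redundancy. Classical decoders, such as that of Welch and Berlekamp (WB)~\cite{WB}, take $O(nr)$ field operations.

Over binary extension fields, the faster decoders use the additive FFT of Lin, Chung, and Han~\cite{LCH}. With it, Lin, Al-Naffouri, and Han~\cite{LAH} encode in $O(n\log r)$ operations and decode in
\begin{equation}\label{eq:old}
O(n\log r+r\log^2r)
\end{equation}
operations. Tang and Han~\cite{TH} lowered the constant in~\eqref{eq:old} by solving the WB key equation with a divide-and-conquer form of the modular approach of Dabiri and Blake~\cite{DB}. Tang \emph{et al.}~\cite{THPC} extended~\eqref{eq:old} to all generalized RS (GRS) codes over $\F_{2^m}$ with $n>2^{m-1}$. Jiang \emph{et al.}~\cite{Jiang} stop the modular approach early when few errors occur. Neiger, Safey El Din, and Tran~\cite{NST} improved the leading constants for rational interpolation by storing all polynomials as evaluations.

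The Fourier transform itself has recently been accelerated. OpenAI~\cite{OAI} computed the complex transform of length $N$ in $O(N(\log N)^{\gamma})$ operations with $\gamma<1$. In characteristic zero the optimal order for linear circuits is now known to be $N\sqrt{\log N}$, by work of OpenAI and Alman; see Ye~\cite{Ye}. Substituting a transform of this speed into the known decoders would save a factor $\sqrt{\log r}$ in~\eqref{eq:old}.

In this paper we save almost a full factor $\log r$. We show that, for an absolute constant $\gamma<1$, every GRS code over $\F_{2^m}$ with $n>2^{m-1}$ can be systematically encoded in $O(n(\log\log r)^\gamma)$ operations, and that $e\le r/2$ errors can be corrected in
\begin{equation}\label{eq:new}
O\big((n+e\log e)(\log\log r)^\gamma\big)
\end{equation}
operations. The decoder is deterministic and is not told $e$. At constant rate, encoding and the correction of up to $n/\log n$ errors thus take $o(n\log\log n)$ operations, and decoding to the full radius takes $o(n\log n\log\log n)$. As in~\cite{TH}, we count field operations, and constants that depend only on the code are precomputed.

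Our starting point is that a systematic encoder and a decoder never need the coefficients of a polynomial. They only need to pass from some of its values to others, which is multiplication by a Cauchy matrix. We place the Cauchy matrix of a subspace, approximately, in a family that depends polynomially on a parameter $T$. Many values of $T$ give the original problem, and equally many give a direct sum of much smaller problems. If the degree in $T$ is small compared with the number of these values, interpolation in $T$ moves a batch of inputs from the first kind of value to the second.

The ingredients taken from elsewhere are as follows. The family is built from Ore's adjoint of an additive polynomial~\cite{Ore} and the associated pairing of Elkies and Poonen (see~\cite{Poonen,FM}). Packing a batch into one polynomial is familiar from~\cite{FY}, and our correction term is a form of the low displacement rank of Cauchy matrices~\cite{GKO}. The key equation solver is that of~\cite{TH}, run on evaluations as in~\cite{NST}. The fact that $\gamma<1$ comes from the method of~\cite{OAI}. Without that method, our proofs give $O(n\log\log r+e\log e\,(\log\log r)^2)$.

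Section~\ref{sec:cauchy} develops the fast Cauchy transform, and Section~\ref{sec:dec} applies it to RS codes. Section~\ref{sec:comp} compares the bounds with earlier ones, and Section~\ref{sec:concl} concludes. The Appendix adapts the saving of~\cite{OAI} to characteristic two.

\section{Fast Cauchy Transform}\label{sec:cauchy}

\subsection{Model and Notation}

Let $K=\F_{2^m}$ with $m\ge2$. A \emph{subspace} is an $\F_2$-subspace of $K$, and $\langle\cdot\rangle$ denotes the $\F_2$-span. We write $\log x$ for $\max(1,\log_2x)$. All implied constants are absolute.

A \emph{linear circuit} has gates $(x,y)\mapsto ax+by$ with constants $a,b\in K$, and its size is the number of gates. Reordering values is free. A circuit for a matrix yields one for its transpose, of size linear in the original size and the two dimensions~\cite[Ch.~13]{BCS}.

For $S\subseteq K$ put $\Gamma_S(x)=\prod_{b\in S}(x-b)$. If $\deg g<|S|$, then
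\begin{equation}\label{eq:lag}
g(x)=\Gamma_S(x)\sum_{b\in S}\frac{g(b)}{\Gamma_S'(b)(x-b)}.
\end{equation}
For a subspace $V$ of dimension $j$ we write $s_V=\Gamma_V=\sum_{i=0}^js_ix^{2^i}$. This polynomial is additive, and its derivative is the nonzero constant $s_0$.

\begin{definition}
The \emph{Cauchy transform} on $V$ is
$(C_Vf)(a)=\sum_{b\in V\setminus\{a\}}f(b)/(a-b)$.
For $\delta\ge0$, let $\D(V,\delta)$ be the least size, divided by $|V|$, of a linear circuit that maps $f|_V$ to $f'|_V$ for every polynomial $f$ with $\deg f<(1-\delta)|V|$. Put $\D(V)=\D(V,0)$.
\end{definition}

Differentiating~\eqref{eq:lag} with $S=V$ shows that $f|_V\mapsto f'|_V$ differs from $C_V$ by a multiple of the identity. Hence $C_V$ costs at most $\D(V)+1$ gates per symbol. The same matrix serves for every coset of $V$. By~\eqref{eq:lag}, one Cauchy transform and two diagonal scalings extend a polynomial of degree less than $|S|$ from a subset $S$ of a coset to the whole coset.

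The FFT of~\cite{LCH} converts between values on $V$ and coordinates in a basis of products of subspace polynomials, using $O(j2^j)$ gates in either direction. The derivative of a basis element is a combination of at most $j$ basis elements. Thus $\D(V)=O(j)$.

We also use the following bound, which is proved in the Appendix and fixes $\gamma$ for the rest of the paper.

\begin{lemma}\label{lem:zeta}
There is a constant $0<\gamma<1$ such that, for $Z=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ and all $u\ge1$, the matrix $Z^{\otimes u}$ has a linear circuit over $\F_2$ of size $O(u^\gamma2^u)$.
\end{lemma}

Put
\[
M(\beta)=\begin{pmatrix}1&\beta\\1&1+\beta\end{pmatrix}=Z\begin{pmatrix}1&\beta\\0&1\end{pmatrix}.
\]
Both factors are involutions, and the second is either the identity or a conjugate of $Z$ by a monomial matrix. So a Kronecker product of $u$ matrices $M(\beta_i)$, and its inverse, cost $O(u^\gamma)$ gates per symbol.

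Our first step shows that a small loss in the degree range can be repaired.

\begin{lemma}\label{lem:exact}
There is a constant $C_1$ such that $\D(V)\le C_1(\D(V,\delta)+\delta j+1)$ for every subspace $V$ of dimension $j\ge1$ and every $\delta>0$.
\end{lemma}
\begin{pf}
For $\delta>1/2$ use the FFT. Otherwise choose subspaces $H\subset H'\subseteq V$, where $|H|$ is the least integer power of two that is at least $\max(1,\delta|V|)$, and $|H'|=2|H|$. By the FFT, Cauchy transforms on $H$ and $H'$ have size $O((\delta j+1)|V|)$. Let $\mathcal D$ be a circuit attaining $\D(V,\delta)$.

Let $J$ be the map $g|_H\mapsto g|_V$ for $\deg g<|H|$. To compute it, first extend $g$ to $H'$. The polynomial $p=gs_V/s_{H'}$ has degree less than $|V|-|H|$. It is a constant multiple of $g$ on $H'$ and vanishes on $V\setminus H'$. Hence $\mathcal D$ gives $p'(a)=g(a)s_V'/s_{H'}(a)$ for all $a\in V\setminus H'$. So $J$ and its transpose can be computed within the claimed bound.

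Now let $\deg f<|V|$. Expanding~\eqref{eq:lag} for $S=V$ at infinity shows that $\deg f<|V|-|H|$ if and only if $\sum_{a\in V}f(a)a^i=0$ for all $i<|H|$, that is, $J^{\mathsf T}f=0$. Let $f_1$ be $J^{\mathsf T}f$ extended by zeros. Since $J$ is the identity on $H$, we have $J^{\mathsf T}(f-f_1)=0$. Therefore $\mathcal D$ differentiates $f-f_1$ correctly.

It remains to compute $C_Vf_1$. On $H$ this is $C_Hf_1$. Outside $H$ it is a diagonal scaling of $J(f_1|_H)$, by~\eqref{eq:lag}.
\end{pf}

\subsection{Dual Subspaces}

For $s_V=\sum_{i=0}^js_ix^{2^i}$ and $\kappa\in K$, define
\begin{equation}\label{eq:b}
s_V^\dagger(\kappa)=\sum_{i=0}^j(\kappa s_i)^{2^{-i}},\qquad
b^V_\kappa(x)=\sum_{0\le l<i\le j}(\kappa s_i)^{2^{l-i}}x^{2^l}.
\end{equation}
Write $\wp(z)=z^2+z$. For fixed $i$, the sum over $l$ telescopes under $\wp$, which gives
\begin{equation}\label{eq:wp}
\wp(b^V_\kappa(x))=\kappa s_V(x)+s_V^\dagger(\kappa)x.
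\end{equation}
We call $V^\vee=\{\kappa\in K:s_V^\dagger(\kappa)=0\}$ the \emph{dual} of $V$. The next lemma collects standard facts about it.

\begin{lemma}\label{lem:dual}
\begin{enumerate}
\item The map $\kappa\mapsto b^V_\kappa|_V$ is an isomorphism from $V^\vee$ onto $\Hom(V,\F_2)$.
\item Every subspace is the dual of exactly one subspace.
\item Suppose that $B^\vee\subseteq W^\vee$. Let $W_0\subseteq W$ be the common kernel of the functionals $b^W_\kappa$ with $\kappa\in B^\vee$, and let $\eta=s_{W_0}$. Then $\eta(W)=B$ and $s_W=s_B\circ\eta$.
\end{enumerate}
\end{lemma}
\begin{pf}
1) The maps $s_V$ and $s_V^\dagger$ are adjoint for the trace form of $K$, so $\dim V^\vee=j$. For $\kappa\in V^\vee$, \eqref{eq:wp} shows that $b_\kappa^V(V)\subseteq\F_2$. If $\kappa\ne0$, then $b_\kappa^V$ has degree $2^{j-1}$ and cannot vanish on $V$.

2) The expression $s_V^\dagger(\kappa)^{2^j}=\sum_i(\kappa s_i)^{2^{j-i}}$ is the unique polynomial in $\kappa$ of degree $2^j$ with root set $V^\vee$ and linear coefficient $1$. So $V^\vee$ determines $V$. An injective map of a finite set to itself is bijective.

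3) Let $\bar W=\eta(W)$. Then $s_W=s_{\bar W}\circ\eta$, and taking adjoints gives $\bar W^\vee\subseteq W^\vee$. For $\kappa\in\bar W^\vee$, the additive polynomials $b_\kappa^{\bar W}\circ\eta$ and $b^W_\kappa$ have the same image under $\wp$, so they are equal. Thus $b^W_\kappa$ vanishes on $W_0$, which means that $\kappa\in B^\vee$. Comparing dimensions gives $\bar W^\vee=B^\vee$, and so $\bar W=B$.
\end{pf}

\subsection{Tables of Multilinear Polynomials}

Fix a subspace $B$, called the \emph{base}, and a tuple $\boldsymbol\kappa=(\kappa_1,\dots,\kappa_c)\in K^c$. The $\kappa_i$ need not be independent.

\begin{definition}
Let $F\in K[y,\zeta_1,\dots,\zeta_c]$ be multilinear in the $\zeta_i$. The \emph{$\boldsymbol\kappa$-table} of $F$ is the function on $B\times\F_2^c$ given by
\[
(y,a)\mapsto F\big(y,\;a_1+b^B_{\kappa_1}(y)^2,\;\dots,\;a_c+b^B_{\kappa_c}(y)^2\big).
\]
\end{definition}

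For fixed $y\in B$, the table is obtained from the $2^c$ coefficients of $F(y,\cdot)$ by applying
\begin{equation}\label{eq:E}
E_y(\boldsymbol\kappa)=\bigotimes_{i=1}^cM\big(b^B_{\kappa_i}(y)^2\big).
\end{equation}
The next lemma says that a table is a collection of RS codewords. Their evaluation set depends only on the span of $B^\vee$ and the $\kappa_i$.

\begin{lemma}\label{lem:table}
Define $W$ by $W^\vee=B^\vee+\langle\kappa_1,\dots,\kappa_c\rangle$. Let $\eta$ be as in Lemma~\ref{lem:dual}, and put $\rho=|W|/|B|=\deg\eta$. Then $B\times\F_2^c$ can be partitioned into copies of $W$ so that the following hold.
\begin{enumerate}
\item For each $F$ and each copy there is $f\in K[x]$ with $\deg f\le(\deg_yF+c)\rho$ such that the tables of $F$ and $\partial F/\partial y$ on that copy are $f|_W$ and $f'|_W/\eta'$.
\item If $\rho=2^c$, so that there is only one copy, then every $f\in K[x]$ arises in this way from some $F$ with $\deg_yF\le(\deg f)/\rho+c$.
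\end{enumerate}
\end{lemma}
\begin{pf}
The linear map $W\to B\times\F_2^c$, $x\mapsto(\eta(x),(b^W_{\kappa_i}(x))_i)$, is injective, because its kernel is annihilated by all of $W^\vee$. The copies are the cosets of its image. As $\eta$ is onto $B$, each coset is parametrized by $x\mapsto(\eta(x),(a_i+b^W_{\kappa_i}(x))_i)$ for some $a\in\F_2^c$. For the image itself we take $a=0$.

Put $z_i=b^W_{\kappa_i}+b^B_{\kappa_i}\circ\eta$ and $\nu_i=s_B^\dagger(\kappa_i)$. By~\eqref{eq:wp},
\begin{equation}\label{eq:AS}
z_i^2+z_i=\nu_i\eta,
\end{equation}
so $\deg z_i\le\rho/2$. Since $b^W_{\kappa_i}(x)\in\F_2$ for $x\in W$, the table of $F$ on the copy is the restriction to $W$ of
\[
f(x)=F\big(\eta(x),a_1+z_1(x)^2,\dots,a_c+z_c(x)^2\big).
\]
This has the stated degree. Squares have derivative zero, so the chain rule proves 1).

For 2), note that $z_i=b^W_{\kappa_i}$ on $W_0$, and that these restrictions form a basis of $\Hom(W_0,\F_2)$. Hence the $z_i$ form a $K$-basis of the span of $x,x^2,x^4,\dots,x^{\rho/2}$. By~\eqref{eq:AS}, each of these $c$ powers is a linear form in $\eta,z_1^2,\dots,z_c^2$. Each monomial of degree less than $\rho$ is a product of at most $c$ of these powers.

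Expanding $f$ in powers of $\eta$ therefore gives $f=F(\eta,z_1^2,\dots,z_c^2)$, where $F$ has total degree at most $(\deg f)/\rho+c$. By~\eqref{eq:AS} we may replace $\zeta_i^2$ by $\zeta_i+\nu_i^2y^2$. Doing so repeatedly makes $F$ multilinear without raising its total degree.
\end{pf}

\begin{lemma}\label{lem:small}
For every subspace $V$ of dimension $j\ge1$, $\D(V)=O(j^\gamma)$.
\end{lemma}
\begin{pf}
We may assume that $w=\lceil2\log j\rceil<j$. Choose $B$ of dimension $w$ with $B^\vee\subset V^\vee$, and let $\boldsymbol\kappa$ be a basis of $V^\vee$ modulo $B^\vee$. If $\deg f<(1-1/j)|V|$, then by Lemma~\ref{lem:table}, $f|_V$ is the table of some $F$ with $\deg_yF<2^w$. Apply $E_y^{-1}$ for every $y$, differentiate the coefficients of $F$ on $B$ by the FFT, and apply $E_y$. This shows that $\D(V,1/j)=O(j^\gamma+w)$. Now use Lemma~\ref{lem:exact}.
\end{pf}

\subsection{Transfer Between Subspaces}

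The cost in Lemma~\ref{lem:small} comes from the matrices $E_y$. When they depend polynomially on a parameter, almost all of their applications can be avoided.

\begin{lemma}\label{lem:twist}
Let $U$ be a subspace of dimension $u\ge1$, let $\theta\in K\setminus U$, and let $(A_{\tau t})$ be the matrix that extends polynomials of degree less than $2^u$ from the points $t\in\theta+U$ to the points $\tau\in U$. Let $1\le c\le2^u$ and $E(T)=\bigotimes_{i=1}^cM(\beta_i(T))$, where $\beta_i\in K[T]$ has degree at most $2^u/c^2$. Then the map
\[
(v_t)_{t\in\theta+U}\mapsto\Big(\sum_tA_{\tau t}E(\tau)E(t)^{-1}v_t\Big)_{\tau\in U},\qquad v_t\in K^{2^c},
\]
and its inverse cost $O(u^\gamma)$ gates per symbol.
\end{lemma}
\begin{pf}
By~\eqref{eq:lag}, $A_{\tau t}=a/(\tau-t)$ with $a=s_U(\theta)/s_U'$. Since $\det M(\beta)=1$, both $E(T)$ and $E(T)^{-1}$ are polynomial matrices of degree at most $\Delta=2^u/c$. Hence
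\[
R(\tau,t)=\frac{E(\tau)E(t)^{-1}-I}{\tau-t}
\]
is a polynomial matrix of degree less than $\Delta$ in each variable. The required output is
\[
\sum_tA_{\tau t}v_t+a\sum_tR(\tau,t)v_t .
\]
The first sum is a Cauchy transform on $U+\langle\theta\rangle$ in each of the $2^c$ coordinates, so Lemma~\ref{lem:small} applies.

For the second sum, choose a subspace $U_0\subseteq U$ with $\Delta\le|U_0|<2\Delta$. Let $\ell_{\tau_0}$ and $\ell_{t_0}$ be the Lagrange polynomials of $U_0$ and $\theta+U_0$. Then
\[
\sum_tR(\tau,t)v_t=\sum_{\tau_0\in U_0}\ell_{\tau_0}(\tau)\sum_{t_0\in\theta+U_0}R(\tau_0,t_0)\sum_t\ell_{t_0}(t)v_t .
\]
The outer sum is a polynomial extension and the inner sum is the transpose of one, so both are covered by Lemma~\ref{lem:small}. By the definition of $R$, the middle sum needs two Cauchy transforms on $U_0+\langle\theta\rangle$ per coordinate, together with $2|U_0|$ products by matrices $E(t_0)^{-1}$ or $E(\tau_0)$. These products take $O(\Delta c2^c)=O(2^{u+c})$ gates in all.

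The inverse map has the same form, with the two cosets exchanged.
\end{pf}

The following lemma is the main step.

\begin{lemma}\label{lem:transfer}
Let $V$ and $W$ be subspaces, with $\dim V=j=u+w+c$, $c\ge1$, and $2^{u-w}\ge j^2$. Let $X_0\subset X\subset V^\vee$ be subspaces of dimensions $w$ and $w+c$. Suppose that there are a subspace $U$ of dimension $u$, an element $\theta\notin U$, and polynomials $\kappa_1,\dots,\kappa_c\in K[T]$ of degree at most $2^{u-w}/j^2$ such that
\[
X_0+\langle\kappa_1(t),\dots,\kappa_c(t)\rangle=
\begin{cases}X,&t\in\theta+U,\\ W^\vee,&t\in U.\end{cases}
\]
Then, for every $\delta\ge0$,
\[
\D(V,\delta+2j/2^w)\le\D(W,\delta)+O(u^\gamma).
\]
\end{lemma}
\begin{pf}
Put $q=2^w$, and define $B$ and $\bar V$ by $B^\vee=X_0$ and $\bar V^\vee=X$. Replace $\kappa_i(T)$ by $\kappa_i(T^q)$, and replace $U$ and $\theta$ by their $q$th roots. The condition on the spans is unchanged. By~\eqref{eq:b}, $b^B_\kappa(y)^2$ is a $K$-linear combination of the powers $\kappa^{2^{-l}}$ with $0\le l<w$. So, for each $y\in B$, the function $t\mapsto b^B_{\kappa_i(t)}(y)^2$ is now given by a polynomial of degree at most $2^u/j^2$. Thus Lemma~\ref{lem:twist} applies to $E_y(\boldsymbol\kappa(T))$.

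Let $f|_V$ be given, with $\deg f<(1-\delta-2j/q)|V|$.

\emph{Step 1: form a batch.} Apply Lemma~\ref{lem:table} with base $\bar V$ and a basis of $V^\vee$ modulo $X$. Inverting~\eqref{eq:E}, which here has $u$ factors, gives the values on $\bar V$ of $2^u$ polynomials of degree at most $2^{-u}\deg f+u$. Index them as $f_t$ with $t\in\theta+U$. Applying~\eqref{eq:E} to the values of their derivatives gives $f'|_V$ up to a known constant. Both conversions cost $O(u^\gamma)$ per symbol, so it remains to differentiate the $f_t$ on $\bar V$.

\emph{Step 2: move the batch.} Now use the base $B$. By Lemma~\ref{lem:table}, after a permutation that depends on $t$, the vector $f_t|_{\bar V}$ is the $\boldsymbol\kappa(t)$-table of some $F_t$ with
\[
\frac{\deg_yF_t}{q}\le\frac{\deg f}{|V|}+\frac{u+c}{q}.
\]
Apply Lemma~\ref{lem:twist} for each $y\in B$. The matrix $A$ does not depend on $y$. So for each $\tau\in U$ we obtain the $\boldsymbol\kappa(\tau)$-table of
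\[
G_\tau=\sum_tA_{\tau t}F_t,
\]
and $G_\tau$ obeys the same bound on its degree in $y$.

\emph{Step 3: differentiate.} By Lemma~\ref{lem:table}, the table of $G_\tau$ splits into evaluations on $W$ of polynomials whose degrees, divided by $|W|$, are at most
\[
\frac{\deg f}{|V|}+\frac{u+2c}{q}<1-\delta.
\]
Differentiating each of them and rescaling gives the $\boldsymbol\kappa(\tau)$-table of $\partial G_\tau/\partial y$. This costs $\D(W,\delta)+O(1)$ per symbol.

\emph{Step 4: move back.} We have $\partial G_\tau/\partial y=\sum_tA_{\tau t}\,\partial F_t/\partial y$. The inverse map of Lemma~\ref{lem:twist} therefore gives the $\boldsymbol\kappa(t)$-table of $\partial F_t/\partial y$. Up to the same permutation and a known constant, this is $f_t'|_{\bar V}$.

Each step acts on exactly $|V|$ symbols, so the costs add up to the stated bound.
\end{pf}

\subsection{Complexity of the Transform}

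Fix $\alpha$ with $K=\F_2(\alpha)$, and put $P_j=\langle1,\alpha,\dots,\alpha^{j-1}\rangle$ for $1\le j\le m$.

\begin{theorem}\label{thm:P}
If $V^\vee=P_j$, then $\D(V)=O((\log j)^\gamma)$. In particular, the Cauchy transform on $K$ has a linear circuit of size $O(2^m(\log m)^\gamma)$.
\end{theorem}
\begin{pf}
Write $\D_j(\delta)$ for $\D(V,\delta)$ when $V^\vee=P_j$. Fix an integer $\ell$ with $C_1(2(2/3)^\ell)^\gamma\le1/2$. The FFT handles bounded $j$, so let $j$ be large. Put
\[
w=\lceil2\log j\rceil,\quad u=3w,\quad j_0=j,\quad j_{i+1}=\lceil j_i^{2/3}\rceil .
\]
Fix $i<\ell$ and let $p=\lceil\sqrt{j_i}\,\rceil$. As $j$ is large, $u\le p$ and $(u+1)p\le j_{i+1}\le j_i-u$.

We apply Lemma~\ref{lem:transfer} in dimension $j_i$, with $X_0=P_w$, $X=P_{j_i-u}$, $U=P_u$, $\theta=\alpha^p$, and the polynomials
\[
\kappa_d(T)=\begin{cases}\alpha^d,&w\le d<j_{i+1},\\
\alpha^{d\bmod p}\,T^{\lfloor d/p\rfloor},&j_{i+1}\le d<j_i-u.\end{cases}
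\]
Their degrees are at most $j\le2^{u-w}/j^2$. For $t\in\alpha^p+P_u$, the element $\kappa_d(t)$ is a binary polynomial in $\alpha$ of degree exactly $d$. So these elements and $P_w$ span $X$. For $t\in P_u$, the elements in the second line have degree less than $(u+1)p\le j_{i+1}$ in $\alpha$, so the span is $P_{j_{i+1}}$. Hence
\[
\D_{j_i}(\delta+2/j)\le\D_{j_{i+1}}(\delta)+O((\log j)^\gamma).
\]
Chaining these $\ell$ inequalities and applying Lemma~\ref{lem:exact} with $\delta=2\ell/j$ gives
\[
\D_j(0)\le C_1\D_{j_\ell}(0)+O((\log j)^\gamma).
\]
For large $j$ we have $\log j_\ell\le2(2/3)^\ell\log j$, so the choice of $\ell$ gives the bound by induction on $j$. Finally, $K^\vee=K=P_m$.
\end{pf}

The key equation solver needs a nested chain of subspaces, whose duals need not have this form. For these we obtain the polynomials $\kappa_i$ by counting.

\begin{lemma}\label{lem:additive}
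Let $\sigma\ge1$, let $Y$ be a subspace of dimension $h\ge2\sigma$, and let $4\sigma m/h\le u<m$. There are a subspace $U$ of dimension $u$ and an element $\theta\notin U$ with the following property. For each $\xi\in K$, some additive polynomial $L$ of degree at most $2^{u-\sigma}$ satisfies $L(U)\subseteq Y$ and $L(\theta)=\xi$.
\end{lemma}
\begin{pf}
Choose $\pi_1,\dots,\pi_u\in K$ independently and uniformly, and consider the $\F_2$-linear map
\[
Y^u\to K^\sigma,\qquad(y_i)\mapsto\Big(\sum_{i=1}^uy_i\pi_i^{2^{-l}}\Big)_{l=1,\dots,\sigma}.
\]
If it is not onto, there is a nonzero $(\mu_l)\in K^\sigma$ such that $\sum_l\mu_l\pi_i^{2^{-l}}$ lies in the trace-orthogonal complement of $Y$ for every $i$. For fixed $(\mu_l)$, the map $\pi\mapsto\sum_l\mu_l\pi^{2^{-l}}$ has fewer than $2^\sigma$ zeros. So this event has probability at most $2^{(\sigma-h)u}\le2^{-2\sigma m}$. By the union bound, the map fails to be onto with probability at most $2^{-\sigma m}\le1/4$. The $\pi_i$ are dependent over $\F_2$ with probability less than $2^{u-m}\le1/2$.

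Fix independent $\pi_1,\dots,\pi_u$ for which the map is onto, and choose $\pi_0$ outside their span. Let $\tilde U^\vee=\langle\pi_0,\dots,\pi_u\rangle$, and let $v_0,\dots,v_u$ be the basis of $\tilde U$ dual to the functionals $b^{\tilde U}_{\pi_i}$. Put $\theta=v_0$ and $U=\langle v_1,\dots,v_u\rangle$.

Given $y_0=\xi$, choose $y_1,\dots,y_u\in Y$ with $\sum_{i=0}^uy_i\pi_i^{2^{-l}}=0$ for $l=1,\dots,\sigma$. Then $L=\sum_{i=0}^uy_ib^{\tilde U}_{\pi_i}$ satisfies $L(v_i)=y_i$. By~\eqref{eq:b}, its coefficient of $x^{2^d}$ for $d>u-\sigma$ is a linear combination of these $\sigma$ sums, and so is zero.
\end{pf}

\begin{theorem}\label{thm:all}
For every subspace $V\subseteq\F_{2^m}$ of dimension $j\ge1$,
\[
\D(V)=O\Big(\Big(\frac{m\log m}{j}\Big)^{\gamma}\Big).
\]
\end{theorem}
\begin{pf}
Let $C$ be a large constant. If $j<C\sqrt{m\log m}$, Lemma~\ref{lem:small} suffices. Otherwise put
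\[
w=\lceil2\log m\rceil,\quad\sigma=2w,\quad h=\lfloor j/8\rfloor,\quad u=\lceil4\sigma m/h\rceil.
\]
As $C$ is large, $h\ge2\sigma$ and $\sigma\le u\le j/4$. We claim that
\begin{equation}\label{eq:claim}
\D(W_1,\delta+2/m)\le\D(W_2,\delta)+O(u^\gamma)
\end{equation}
whenever $\dim(W_1^\vee\cap W_2^\vee)\ge h$ and $\dim W_2\le\dim W_1-u$.

Choose $X_0\subset Y\subseteq W_1^\vee\cap W_2^\vee$ of dimensions $w$ and $h$, and choose $X\supseteq Y$ of codimension $u$ in $W_1^\vee$. Take a basis $\xi_1,\dots,\xi_c$ of $X$ modulo $X_0$, and a list $\xi_1',\dots,\xi_c'$ spanning $W_2^\vee$ modulo $X_0$. Let both begin with the same basis of $Y$ modulo $X_0$.

Take $U$ and $\theta$ from Lemma~\ref{lem:additive}. Put $\kappa_i=\xi_i$ for $i\le h-w$. For the other $i$ put $\kappa_i(T)=\xi_i'+L_i(T)$, where $L_i(U)\subseteq Y$ and $L_i(\theta)=\xi_i+\xi_i'$. The degrees are at most $2^{u-\sigma}\le2^{u-w}/m^2$. The span of $X_0$ and the $\kappa_i(t)$ always contains $Y$. Modulo $Y$, the value $\kappa_i(t)$ is $\xi_i$ on $\theta+U$ and $\xi_i'$ on $U$. So Lemma~\ref{lem:transfer} gives~\eqref{eq:claim}.

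Now let $Y_1\subset V^\vee$ have dimension $\lceil j/2\rceil$, and define $V'$ and $V''$ by $(V')^\vee=Y_1+P_h$ and $(V'')^\vee=P_h$. Since $j/2\le\dim V'\le3j/4$, the claim applies to $(V,V')$ and to $(V',V'')$. With Theorem~\ref{thm:P} it gives $\D(V,4/m)=O(u^\gamma)$. As $u=O((m/j)\log m)$, Lemma~\ref{lem:exact} finishes the proof.
\end{pf}

\section{Reed--Solomon Coding Based on the Cauchy Transform}\label{sec:dec}

After its coordinates are scaled, an $(n,k)$ GRS code over $K$ has the form
\begin{equation}\label{eq:code}
\Big\{(c_a)_{a\in\mathcal A}:\ \sum_{a\in\mathcal A}c_aa^i=0\ \text{ for }0\le i<r\Big\},
\end{equation}
where $\mathcal A\subseteq K$, $|\mathcal A|=n$, and $r=n-k\ge1$. The full-length codes of~\cite{TH} are the case $\mathcal A=K$, and their shortened codes also have this form. We assume that $n>2^{m-1}$, and we extend all words by zeros to $K$. Put
\[
\mathcal L=(\log\log r)^\gamma .
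\]

\begin{lemma}\label{lem:thin}
Let $R\subseteq K$ with $|R|\le2r$. The columns of $C_K$ indexed by $R$ form a matrix with a linear circuit of size $O(n\mathcal L)$, and so do the rows indexed by $R$.
\end{lemma}
\begin{pf}
As $C_K$ is symmetric, it suffices to treat the columns. If $8r^2>2^m$, use Theorem~\ref{thm:P} for $K$. Otherwise choose $j$ with $4r^2\le2^j<8r^2$, and let $V^\vee=P_j$.

Outside $R$ we must evaluate $\sum_{b\in R}f(b)/(x-b)=g(x)/\Gamma_R(x)$, where $\deg g<2r$. On each coset of $V$, evaluate the sum directly at $2r$ points outside $R$, using $O(r^2)=O(|V|)$ gates. Then extend $g$ to the coset, which takes $O(|V|\mathcal L)$ gates by Theorem~\ref{thm:P}. The outputs on $R$ take a further $O(r^2)$ gates.
\end{pf}

\subsection{Syndromes and Encoding}

For a word $\mathbf y$ and a set $R\subseteq K$ with $|R|\le r$, we use the generalized syndrome, as in~\cite{THPC}:
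\[
S(x)=\sum_{b\in K}y_b\,\frac{\Gamma_R(x)-\Gamma_R(b)}{x-b}.
\]
It has degree less than $|R|$. Its coefficients are a unitriangular transform of the sums $\sum_by_bb^i$ with $i<|R|$. Thus $S=0$ exactly when $\mathbf y$ satisfies the first $|R|$ checks in~\eqref{eq:code}. For $a\in R$,
\begin{equation}\label{eq:synd}
S(a)=y_a\Gamma_R'(a)+\sum_{b\notin R}\frac{y_b\Gamma_R(b)}{a-b}.
\end{equation}
By Lemma~\ref{lem:thin}, these values take $O(n\mathcal L)$ operations.

To encode, let $R\subseteq\mathcal A$ be any fixed set of $r$ check positions, and solve $S(a)=0$ for $y_a$ in~\eqref{eq:synd}. Systematic encoding and testing membership in the code therefore take $O(n\mathcal L)$ operations.

\subsection{The Key Equation}

Fix subspaces $V_0\subset V_1\subset\dots\subset V_m=K$ with $\dim V_i=i$. List $K$ as $\omega_0,\omega_1,\dots$ so that each $V_i$ comes first and each of its cosets is a consecutive block. For $1\le t\le r/2$, take $R=\{\omega_0,\dots,\omega_{2t-1}\}$, and let $\mu$ be the least integer with $2^\mu\ge2t$.

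The WB key equation asks for polynomials $(\Lambda,N)$ with
\begin{equation}\label{eq:key}
S(a)\Lambda(a)+N(a)=0\qquad(a\in R).
\end{equation}
The \emph{rank} of a pair $(\Lambda,N)$ is $\max(2\deg\Lambda,1+2\deg N)$. We use the modular approach in the following form~\cite[Lemma~5 and Algorithm~1]{TH}. There are $2\times2$ polynomial matrices $\Psi_0,\dots,\Psi_{2t-1}$ of degree at most one with these properties.
\begin{itemize}
\item The matrix $\Psi_i$ is computed in $O(1)$ operations from two integer counters, which are updated at the same time, and from the vector $\Psi_{i-1}(\omega_i)\cdots\Psi_0(\omega_i)\,(S(\omega_i),1)^{\mathsf T}$.
\item The rows of $\Psi_{2t-1}\cdots\Psi_0$ form a basis of the $K[x]$-module of solutions of~\eqref{eq:key}. Their ranks are the final values of the counters, and they sum to $4t+1$.
\end{itemize}
Let $(\Lambda,N)$ be the row of smaller rank. Then $\deg\Lambda\le t$ and $\deg N<t$. The following fact is standard.

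\begin{lemma}\label{lem:key}
Suppose that $\mathbf y$ is a codeword plus an error vector $(\epsilon_b)$ with support $\mathcal E$, where $|\mathcal E|\le t$. Then the roots of $\Lambda$ are exactly the elements of $\mathcal E$, and
\begin{equation}\label{eq:forney}
\epsilon_b=\frac{N(b)}{\Gamma_R(b)\Lambda'(b)}\qquad(b\in\mathcal E\setminus R).
\end{equation}
\end{lemma}
\begin{pf}
Put $\lambda=\Gamma_{\mathcal E}$, $\Omega=\sum_{b\in\mathcal E}\epsilon_b\lambda/(x-b)$, and $\nu=\sum_{b\in\mathcal E}\epsilon_b\Gamma_R(b)\lambda/(x-b)$. Then $S\lambda=\Gamma_R\Omega+\nu$, so $(\lambda,\nu)$ solves~\eqref{eq:key}. Write $S\Lambda=\Gamma_RQ+N$. Eliminating $S$ gives
\[
\Gamma_R(\Lambda\Omega+\lambda Q)=\Lambda\nu+\lambda N.
\]
The right side has degree less than $2t$, so both sides vanish. Since $\gcd(\lambda,\Omega)=1$, we get $(\Lambda,N)=g\cdot(\lambda,\nu)$ for a polynomial $g$. As $(\Lambda,N)$ belongs to a basis of the solution module, $g$ is a nonzero constant. Finally, $\nu(b)=\epsilon_b\Gamma_R(b)\lambda'(b)$ for $b\in\mathcal E$.
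\end{pf}

\begin{lemma}\label{lem:solve}
Given $S$ on $R$, the values of $\Lambda$, $\Lambda'$, and $N$ on $V_\mu$ can be computed in $O(tm(\log m)^\gamma)$ operations.
\end{lemma}
\begin{pf}
Put $\Psi_l=I$ for $l\ge2t$. A \emph{block} is a coset $\mathcal B$ of some $V_i$ inside $V_\mu$. Let $\Psi_{\mathcal B}$ be the product of the $\Psi_l$ with $\omega_l\in\mathcal B$, in decreasing order of $l$. Its degree is at most $|\mathcal B|$.

We process blocks recursively. For each $a\in\mathcal B\cap R$, the call for $\mathcal B$ receives the vector $(S(a),1)^{\mathsf T}$, multiplied by the values at $a$ of all the matrices that precede $\mathcal B$. Unless $\mathcal B=V_\mu$, the call returns the values of $\Psi_{\mathcal B}$ on the parent block, which has size $2|\mathcal B|$. For a single point this takes $O(1)$ operations. For a block with halves $\mathcal B_0$ and $\mathcal B_1$ we proceed as follows.
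\begin{enumerate}
\item Call $\mathcal B_0$, obtaining $\Psi_{\mathcal B_0}$ on $\mathcal B$.
\item Multiply the vector at each $a\in\mathcal B_1\cap R$ by $\Psi_{\mathcal B_0}(a)$. Then call $\mathcal B_1$, obtaining $\Psi_{\mathcal B_1}$ on $\mathcal B$.
\item Both matrices have degree less than $|\mathcal B|$. Extend their eight entries to the parent block by~\eqref{eq:lag}, and form $\Psi_{\mathcal B_1}\Psi_{\mathcal B_0}$ pointwise.
\end{enumerate}
At the root we omit the extension and multiply on $V_\mu$. We select the row of smaller rank. Since $\deg\Lambda\le t<2^\mu$, we can then differentiate $\Lambda$ on $V_\mu$.

By Theorem~\ref{thm:all}, the total cost is
\[
O\Big(2^\mu\sum_{i=1}^\mu(\D(V_i)+1)\Big)
=O\Big(t(m\log m)^\gamma\sum_{i=1}^mi^{-\gamma}\Big)=O(tm(\log m)^\gamma),
\]
where the last step uses $\gamma<1$.
\end{pf}

\subsection{The Decoding Algorithm}

Algorithm~\ref{alg:dec} doubles a guess $t$ for the number of errors until the result can be verified. It is stated for $r\ge2$; for $r=1$, decoding is just the membership test.

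\begin{algorithm}[h]
\caption{Decoding by Cauchy Transforms}\label{alg:dec}
\begin{algorithmic}[1]
\REQUIRE A received word $\mathbf y$.
\ENSURE The codeword within distance $\lfloor r/2\rfloor$ of $\mathbf y$, or ``failure'' if there is none.
\STATE Set $t=\min(\lceil n/m\rceil,\lfloor r/2\rfloor)$.
\STATE Compute $S$ on $R=\{\omega_0,\dots,\omega_{2t-1}\}$ by~\eqref{eq:synd}.
\STATE Compute $\Lambda,\Lambda',N$ on $V_\mu$ by Lemma~\ref{lem:solve}, and extend them to $K$ by~\eqref{eq:lag}.
\STATE In a copy $\mathbf c$ of $\mathbf y$, correct each root $b\notin R$ of $\Lambda$ by~\eqref{eq:forney}. If a denominator is zero, go to line 7.
\STATE Recompute the symbols of $\mathbf c$ on $R$ so that its syndrome~\eqref{eq:synd} vanishes.
\STATE If $\mathbf c$ vanishes outside $\mathcal A$, satisfies all $r$ checks, and is within distance $t$ of $\mathbf y$, return $\mathbf c$.
\STATE If $t=\lfloor r/2\rfloor$, return ``failure''. Otherwise set $t=\min(2t,\lfloor r/2\rfloor)$ and go to line 2.
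\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
There is an absolute constant $\gamma<1$ such that the following holds for every $(n,k)$ GRS code over $\F_{2^m}$ with $n>2^{m-1}$ and $r=n-k\ge1$, given precomputed data that depend only on the code and its check positions.
\begin{enumerate}
\item Systematic encoding and error detection take $O(n(\log\log r)^\gamma)$ field operations.
\item Any $e\le\lfloor r/2\rfloor$ errors are corrected in $O((n+e\log e)(\log\log r)^\gamma)$ field operations.
\item If no codeword lies within distance $\lfloor r/2\rfloor$, this is reported in $O((n+r\log r)(\log\log r)^\gamma)$ field operations.
\end{enumerate}
\end{theorem}
\begin{pf}
Part 1) was shown after~\eqref{eq:synd}. Any word returned by Algorithm~\ref{alg:dec} is the unique codeword within distance $\lfloor r/2\rfloor$. By Lemma~\ref{lem:key}, the round with guess $t$ returns it whenever $e\le t$.

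Since $|V_\mu|<4t\le2r$, Lemmas~\ref{lem:thin} and~\ref{lem:solve} bound the cost of a round by
\[
O\big(n\mathcal L+tm(\log m)^\gamma\big).
\]
If $r\le\sqrt n$, the second term is $O(n)$. If $r>\sqrt n$, then $(\log m)^\gamma=O(\mathcal L)$. In either case the first round, in which $tm=O(n)$, costs $O(n\mathcal L)$.

Further rounds occur only if $e>n/m$. Then $m=O(\log e)$ and $(\log m)^\gamma=O(\mathcal L)$. Each further round has $tm\ge n$, so it costs $O(tm\mathcal L)$. The guesses sum to $O(e)$, which proves 2). The same count with $\lfloor r/2\rfloor$ in place of $e$ proves 3).
\end{pf}

\section{Comparison and Analysis}\label{sec:comp}

Table~\ref{tab:comp} compares Theorem~\ref{thm:main} with the FFT-based methods. The gain applies to the key equation as well as to the syndrome and the root search, so it is present at every rate.

\begin{table}[h]
\caption{Orders of the Numbers of Field Operations, with $\mathcal L=(\log\log r)^\gamma$}\label{tab:comp}
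\centering
\begin{tabular}{|l|c|c|}
\hline
Task & Methods in~\cite{LAH,TH,THPC} & This paper\\ \hline
Systematic encoding, error detection & $n\log r$ & $n\mathcal L$\\ \hline
Decoding $\lfloor r/2\rfloor$ errors & $n\log r+r\log^2r$ & $(n+r\log r)\mathcal L$\\ \hline
\quad with $r=\Theta(n/\log n)$ & $n\log n$ & $n\mathcal L$\\ \hline
\quad with $r=\Theta(n)$ & $n\log^2n$ & $(n\log n)\mathcal L$\\ \hline
\end{tabular}
\end{table}

The exponent $\gamma$ enters only through Lemma~\ref{lem:zeta}. The value obtained in the Appendix is very close to $1$. Any smaller positive exponent for $Z^{\otimes u}$ over $\F_2$ carries over unchanged to Theorems~\ref{thm:P}--\ref{thm:main}. With the classical exponent $1$, the only change is that the sum in Lemma~\ref{lem:solve} gains a factor $\log m$.

The improvement is asymptotic. Its constants are very large, and we make no claim of an advantage over~\cite{TH} at practical lengths. The precomputation, which includes the choices in Lemma~\ref{lem:additive}, is not counted. The encoder is systematic, and we claim no such bound for passing between the coefficients of a polynomial and its values.

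\section{Conclusion}\label{sec:concl}

We have shown that the Cauchy transform on a binary field with $n$ elements takes $o(n\log\log n)$ operations. As a consequence, one factor $\log(n-k)$ in each term of the known decoding complexity can be replaced by $(\log\log(n-k))^\gamma$ with $\gamma<1$.

Two natural targets remain open. One is encoding in $O(n)$ operations at constant rate. The other is decoding in $O(n\log(n-k))$ operations for all parameters. Theorem~\ref{thm:main} meets the second whenever $e=O(n/(\log\log n)^\gamma)$. In general it misses each target by the factor $(\log\log n)^\gamma$.

\appendix[Proof of Lemma~\ref{lem:zeta}]

The argument adapts the method of OpenAI~\cite{OAI} to characteristic two, and we claim no novelty for it. A three-pass arrangement is credited to Bebel in~\cite{Ye}, where much stronger bounds of this type are developed. We work over $\F_{16}$. Expanding all values in a basis turns the final circuit into one over $\F_2$, at the cost of a constant factor.

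\emph{1) A ternary transform.} Let $\omega\in\F_{16}$ have order $3$, and let $Q(\xi)=\sum_i\xi_i^2$ on $\F_3^d$. Let $G_d=G_1^{\otimes d}$ be the operator on functions $\F_3^d\to\F_{16}$ that multiplies the Fourier coefficient at $\xi$ by $\omega^{Q(\xi)}$. Let $g(d)$ be its least cost per symbol. We first show that $g(d)=O(d^\gamma)$.

Let $d$ be even. Since $(a+b)^2+(a-b)^2=-(a^2+b^2)$ in $\F_3$, a permutation $\Pi$ of $\F_3^d$ conjugates $G_d^{-1}$ to $G_d$. A \emph{register} is a function on $(\F_3^d)^{148}$, whose argument consists of $148$ blocks. A \emph{call} applies $G_d$ along one block of one register, with arbitrary permutations of the entries before and after.

\emph{2) One pass.} Select $50$ blocks. For nonzero $v\in\F_3^{50}$, let $\Phi_v$ multiply the Fourier coefficient at $(\xi_1,\dots,\xi_{50})$ by $\omega^{Q(\sum_iv_i\xi_i)}$. These operators commute, and each of $\Phi_v^{\pm1}$ is one call. Their product over any orthonormal basis of $\F_3^{50}$ is the same operator $\Phi$, namely $G_d$ on all the selected blocks. By Witt's theorem, every orthonormal set extends to an orthonormal basis.

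Identify each $4$-subset $S$ of $\{1,\dots,50\}$ with its indicator vector, which has norm $1$. Two such vectors are orthogonal, written $S\perp T$, exactly when $|S\cap T|\in\{0,3\}$. The integer $\binom i2+i+1$ is odd for $i=0,3,4$ and even for $i=1,2$. So if $H$ is the adjacency matrix of $\perp$, then in characteristic two
\[
I+H=LR,
\]
where the inner dimension of the product is $\binom{50}2+50+1=1276$.

Take data registers $x_S,y_S$ for all $S$, and auxiliary registers $a_{ST}$ for $S\perp T$ and $b_1,\dots,b_{1276}$. All have arbitrary contents. We say that a register holds the value $v$ \emph{in the frame} $\Theta$ if it stores $\Theta v$. Initially $x_T$ is regarded as being in the frame $\Phi_T$, and all other registers in the frame $I$. Perform the following additions in order, each after moving the registers involved to the stated frame.
\[
\begin{array}{ll}
y_S\gets y_S+\sum_Ta_{ST}+(Lb)_S&\text{in the frame }I,\\
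a_{ST}\gets a_{ST}+x_T&\text{in the frame }\Phi_T,\\
b\gets b+Rx&\text{in the frame }\Phi,\\
y\gets y+Lb&\text{in the frame }I,\\
y_S\gets y_S+\sum_Ta_{ST}&\text{in the frame }\Phi\Phi_S^{-1},\\
a_{ST}\gets a_{ST}+x_T,\quad b\gets b+Rx&\text{in the frame }\Phi.
\end{array}
\]
The changes of frame take $49$ calls for each data register, $1+48+1=50$ for each $a_{ST}$, and $150$ for each $b_i$.

The net effect on the values is $y\gets y+(H+LR)x=y+x$. In terms of stored contents, each auxiliary register is multiplied by $\Phi$, and
\[
(x_S,y_S)\mapsto\Phi\Phi_S^{-1}\,(x_S,\ y_S+\Phi_S^{-1}x_S).
\]
Conjugating this pair by an orthogonal change of variables turns $S$ into the first unit vector. Let $G$ denote $G_d$ on the first selected block. The pass then performs $y\gets y+G^{-1}x$ and applies $G_d$ to the other $49$ selected blocks of both registers. Using $\Pi$, we may replace $G^{-1}$ by $G$.

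\emph{3) Three passes.} Run three passes that share their first block and otherwise use disjoint blocks; note that $148=1+3\cdot49$. Let them perform
\[
y\gets y+G^{-1}x,\qquad x\gets x+Gy,\qquad y\gets y+G^{-1}x.
\]
The composite is $(x,y)\mapsto(Gy,G^{-1}x)$. After a swap and a conjugation by $\Pi$, every data register has received $G_{148d}$ in only $147$ calls.

Use fresh auxiliary registers in each pass, and complete their transforms with $98$ calls each. Compared with $148$ calls per register, the total saving is
\[
2\tbinom{50}4-3\cdot100\cdot1276=460600-382800>0.
\]
Add registers, transformed directly, until their number is a power $3^l$. Then $G_{148d}$ is applied to $3^l$ registers with at most $148\cdot3^l-1$ calls and $O(1)$ further gates per symbol.

Write any large $d'$ as $148d+l+i$ with $d$ even and $0\le i<296$. Treating $l+i$ coordinates directly gives
\[
g(d')\le(148-3^{-l})\,g(d)+O(1).
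\]
Hence $g(d)=O(d^\gamma)$ for all $d$, where $\gamma=\log_{148}(148-3^{-l})<1$.

\emph{4) From $G_1$ to $Z$.} Let $\mathcal G\subseteq GL_6(\F_{16})$ be the finite group generated by $G_1\oplus G_1$ and the monomial matrices. For each $A\in\mathcal G$, the power $A^{\otimes d}$ costs $O(d^\gamma)$ per symbol. The matrix $G_1=(\omega^{2(x-y)^2})_{x,y}$ is a Fourier matrix up to diagonal factors. So $\mathcal G$ contains $C\oplus C$ for every invertible $3\times3$ circulant $C$.

Choose $\beta$ with $\beta^3\notin\{0,1\}$, and let $C$ be the circulant with first column $v=\mathbf e_1+\beta\mathbf e_2$. It is invertible, and its inverse has no zero entry. So
\[
A=C\diag(\beta,1,1)C^{-1}=I+vw^{\mathsf T}\quad\text{with }w_3\ne0,
\]
and $A\oplus I\in\mathcal G$. With $D=\diag(1,1,\beta)$ we have $DAD^{-1}A^{-1}=I+\varepsilon v\mathbf e_3^{\mathsf T}$ for some $\varepsilon\ne0$. A further commutator with $\diag(\beta,1,1)$ gives $I+\varepsilon(\beta+1)\mathbf e_1\mathbf e_3^{\mathsf T}$. Conjugating by monomial matrices shows that $\mathcal G$ contains all elementary transvections, and hence $Z\otimes I_3$.

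Thus $3^d$ copies of $Z^{\otimes d}$ can be computed with $O(d^\gamma)$ gates per symbol. For $u\ge3$ put $d=\lfloor u/3\rfloor$. Then $Z^{\otimes u}$ consists of three rounds of $2^{u-d}\ge3^d$ copies of $Z^{\otimes d}$, followed by at most two single factors. Padding the number of copies to a multiple of $3^d$ at most doubles it. This proves the lemma.\hfill$\square$

\end{document}
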